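\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,hyperref}
\usepackage[a4paper,margin=1.1in]{geometry}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{1em}{}[.]
\setlist{noitemsep,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\fol}{\mathfrak{fol}}
\newcommand{\Marcut}{M\u{a}rcu\c{t}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}

\title{Poisson diffeomorphisms and a closed subgroup theorem for diffeomorphism groups}
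\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed subgroup of the diffeomorphism group of a compact manifold is a regular Fr\'echet Lie group, and that a closed Lie algebra of vector fields integrates to a regular Lie subgroup exactly when it is invariant under its own flows. In particular, the Poisson diffeomorphisms of any compact Poisson manifold form a regular Lie group whose Lie algebra consists of the Poisson vector fields. Nothing is assumed about the rank or the singularities of the Poisson structure.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

A Poisson manifold $(M,\pi)$ carries a bivector field with $[\pi,\pi]=0$. Its symmetries form the group $\Diff(M,\pi)$ of diffeomorphisms preserving $\pi$, and its infinitesimal symmetries form the Lie algebra $\X(M,\pi)$ of Poisson vector fields. Those that preserve each symplectic leaf form the subgroup $\Fol(M,\pi)$ and the subalgebra $\fol(M,\pi)$. This paper is about the question whether these groups are Lie groups with these Lie algebras. Unless stated otherwise, $M$ is compact and without boundary.

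\subsection*{The Poisson diffeomorphism group}
For symplectic manifolds the answer is classical \cite{EM}, and Rybicki treated $\Fol(M,\pi)$ when $\pi$ has constant rank \cite{Ryb}. Smilde \cite{Smi} showed that the coisotropic bisections of a linearizable Poisson groupoid form a Lie group. He deduced that $\Diff(M,\pi)$ is a regular Lie group for log-symplectic, elliptic symplectic, scattering-symplectic and cosymplectic manifolds. All these results rest on a normal form, and none is available for a general Poisson structure. In the other direction, \Marcut{} \cite{Mar} found compact examples in which $\Diff(M,\pi)$ is not locally path-connected in the $C^\infty$-topology. So one cannot ask for an embedded Lie subgroup of $\Diff(M)$.

The appropriate notion, also used in \cite{Smi}, is the following. A subgroup $G\subset\Diff(M)$ is an \emph{initial Lie subgroup} if it is a Lie group, the inclusion is smooth with injective differential, and every curve in $G$ that is smooth in $\Diff(M)$ is smooth in $G$. Such a structure is unique. The group is \emph{regular} if smooth curves in its Lie algebra integrate to curves in the group, smoothly in parameters \cite{Mil,KM}. All our Lie groups are modelled on Fr\'echet spaces, where the smoothness notions of \cite{Mil} and \cite{KM} agree.

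\begin{theorem}[Theorem \ref{thm:poisson}]
For every compact Poisson manifold, $\Diff(M,\pi)$ and $\Fol(M,\pi)$ are regular initial Lie subgroups of $\Diff(M)$, with Lie algebras $\X(M,\pi)$ and $\fol(M,\pi)$.
\end{theorem}

\subsection*{Closed subgroups}
The statement about $\Diff(M,\pi)$ is a case of an analogue of Cartan's closed subgroup theorem.

\begin{theorem}[Theorem \ref{thm:closed}]\label{thm:introclosed}
Every closed subgroup $G\subset\Diff(M)$ is a regular initial Lie subgroup, with Lie algebra $\{X\in\X(M):\exp(\RR X)\subset G\}$.
\end{theorem}

Its manifold topology may be finer than the $C^\infty$-topology, and it may have uncountably many components. Both are unavoidable \cite{Mar,MNR}. The closest general result that we know is Omori's Frobenius theorem \cite{Omo}. In the form recalled in \cite{MNR}, it integrates a subalgebra that is the kernel of a differential operator belonging to an elliptic complex. See also \cite{Les}, and the surveys \cite{Nee,GN}. Arbitrary subgroups of infinite-dimensional Lie groups need not be initial Lie subgroups \cite{Glo2}.

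\subsection*{Closed subalgebras}
Milnor asked whether every closed subalgebra of the Lie algebra of a Lie group comes from a Lie subgroup, and Omori gave a counterexample; see \cite[\S8]{Glo1}. There is an evident obstruction. On the circle, the span of $\partial_\theta$ and the vector fields supported in a fixed closed arc is a closed subalgebra, but rotations do not preserve it. Call a closed subalgebra $\g\subset\X(M)$ \emph{stable} if $(\exp X)_*\g=\g$ for all $X\in\g$. For initial subgroups of $\Diff(M)$, instability turns out to be the only obstruction.

\begin{theorem}[Theorem \ref{thm:algebra}]\label{thm:introalgebra}
A closed subalgebra of $\X(M)$ is the Lie algebra of a regular initial Lie subgroup of $\Diff(M)$ if and only if it is stable.
\end{theorem}

\subsection*{The chart}
The exponential map of $\Diff(M)$ is not a chart. A closed subalgebra $\g$ comes with neither a complement nor smoothing operators, so the Nash--Moser theorem \cite{Ham} does not apply either. Instead we construct a substitute $L_t$ for the logarithm, with values in $\g$, and solve
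\[
\dot g_t=t^{-1}L_t(g_t)\circ g_t,\qquad g_t=\mathrm{id}+tX+o(t).
\]
The chart is $X\mapsto g_1$. For a true logarithm this would be the exponential map. But the derivative of $L_t$ is bounded in every $C^k$-norm, so the linearized equation can be solved in both directions.

To define $L_t(g)$, we approximate $g$ by $\exp Z$, with $Z$ taken from a finite-dimensional subspace of $\g$. The Baker--Campbell--Hausdorff formula then expresses the logarithm of $g$ through $Z$ and the logarithms of much smaller diffeomorphisms, and we repeat (Section \ref{sec:log}). The difficulty is that $Z$ cannot be chosen with all its $C^k$-norms under control at once. We control them one at a time, giving priority to the lower ones (Section \ref{sec:reg}). This is possible because the estimates are carried by paths in the group: composition does not lose derivatives, whereas the Lie bracket does.

Several ingredients are borrowed. Obtaining a chart from an Euler-like vector field is a familiar device, see \cite{BLM}. The rapidly decreasing scales and the use of interpolation come from the Nash--Moser method, and the patching is in the style of Whitney's extension theorem.

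\subsection*{Applications}
We list some consequences.

\begin{example}[Geometric structures]
The diffeomorphisms preserving any family of tensors, distributions or closed subsets form a closed subgroup, so Theorem \ref{thm:introclosed} applies to them. It applies equally to automorphism groups of Dirac and generalized complex structures, and to centralizers.
\end{example}

\begin{example}[Foliations]
The automorphism group of any foliation of a compact manifold is a regular Lie group. Leslie asserted that it is a Fr\'echet Lie group, but his proof has a gap \cite{MNR}. Meersseman, Nicolau and Rib\'on \cite{MNR} treated Riemannian and transversely holomorphic foliations, and showed that in general there is no \emph{second countable} such structure.
\end{example}

\begin{example}[Almost injective Lie algebroids]
Smilde \cite{Smi} expected that an almost injective Lie algebroid whose anchor is a topological embedding on sections is isotopically closed. This means that every isotopy through inner automorphisms is generated by sections. Corollary \ref{cor:algebroid} confirms this over a compact base.
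\end{example}

\begin{example}[Non-compact manifolds]
Let $(M,\pi)$ be any Poisson manifold and $Q\subset M$ a compact set. The Poisson diffeomorphisms supported in $Q$ form a closed subgroup of the diffeomorphism group of the double of a compact neighbourhood of $Q$. Hence they form a regular Lie group. We do not treat the union of these groups over all $Q$.
\end{example}

\section{Paths of diffeomorphisms}

\subsection{Estimates}
Let $d=\dim M$. Embed $M$ in a Euclidean space, and let $P$ be the field of orthogonal projections onto the tangent spaces. Vector fields and diffeomorphisms are regarded as maps to the Euclidean space, and $e$ is the identity. Let $\|v\|_k$ be the largest supremum norm of the covariant derivatives of $v$ of order at most $k$, and put $|g|_k=\|g-e\|_k$. For a family $c$ of diffeomorphisms parametrized by a cube $Q$, $|c|_k$ is the $C^k$-norm of $c-e$ on $Q\times M$. Distances are measured in $C^0$ unless we say otherwise. We write $v=O(\beta)$ if $\|v\|_k\le C_k\beta$ for \emph{every} $k$. Put $\Ad_g=g_*$ and
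\[
\kappa(g)=P(g-e),\qquad \ell(g)=P(e-g^{-1}).
\]
The map $\kappa$ is a chart of $\Diff(M)$ on a $C^1$-neighbourhood of $e$.

We use the interpolation inequality $\|v\|_k\le C\|v\|_0^{1-k/m}\|v\|_m^{k/m}$ and the usual tame estimates for composition \cite[Appendix A]{Hor}, \cite[II.2]{Ham}. Let $\eta>0$ be a small constant. For $k\ge1$, and for diffeomorphisms or families with $|\cdot|_1\le\eta$,
\begin{gather}
|fg|_k\le(1+C_k|g|_1)|f|_k+(1+C_k|f|_1)|g|_k,\qquad |g^{-1}|_k\le(1+C_k|g|_1)|g|_k,\label{eq:two}\\
|f_1\cdots f_n|_k\le C_k\sum|f_i|_k\quad\text{if }\sum|f_i|_1\le\eta,\label{eq:short}\\
|f_1\cdots f_n|_k\le C_k^n\max|f_i|_k,\qquad \|f_1\cdots f_n-f'_1\cdots f'_n\|_0\le C^n\max\|f_i-f_i'\|_0,\label{eq:long}\\
|bgb^{-1}|_k\le C_k|g|_k\quad\text{if }|b|_{k+1}\le1.\label{eq:conj}
\end{gather}
The leading coefficients $1$ in \eqref{eq:two} will matter. They come from $fg-e=(f-e)\circ g+(g-e)$: every term of $\nabla^i(v\circ g)$ other than $g^*\nabla^iv$ contains a covariant derivative of $dg$, and these vanish for $g=e$. The flow $g$ of a time-dependent field $u_t$ satisfies $|g|_k\le C_k\int\|u_t\|_k\,dt$ if $\int\|u_t\|_1\,dt\le\eta$. All this remains true for maps whose derivatives of order $k-1$ are Lipschitz.

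Finally, we have the following first order approximations in $C^0$:
\begin{equation}\label{eq:first}
g-e\approx\kappa(g)\approx\ell(g),\qquad \kappa(fg)\approx\kappa(f)+\kappa(g),\qquad \kappa(bgb^{-1})\approx\Ad_b\kappa(g).
\end{equation}
For $|b|_2\le\eta$ the errors are at most $C(|f|_1+|g|_1)^2$.

\subsection{Stable subalgebras}
From now until Theorem \ref{thm:main} we fix a stable closed subalgebra $\g\subset\X(M)$. Its normalizer $N(\g)=\{g:\Ad_g\g=\g\}$ is a closed subgroup containing $\exp\g$. It therefore contains the flow of every piecewise continuous, absolutely integrable curve in $\g$, since such a flow is a limit of products of exponentials.

\begin{definition}
A \emph{$\g$-curve} is a smooth curve $\varphi$ in $N(\g)$ with $\dot\varphi\circ\varphi^{-1}\in\g$. A \emph{path} is a $\g$-curve $c:[0,1]\to N(\g)$ with $c(0)=e$. The endpoints $c(1)$ of paths form a group $G_0$.
\end{definition}

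Products, inverses, reparametrizations and $N(\g)$-translates of $\g$-curves are $\g$-curves. The first lemma replaces a path with a small endpoint by an almost straight one. The point is that the cost is a power of $\delta$ which does not depend on $k$, and that no derivative is lost.

\begin{lemma}[Straightening]\label{lem:straight}
Let $c$ be a path with $|c|_{100}\le\eta$ and $|c(1)|_0\le\delta\le1$. There is a path $\bar c$ with the same endpoint such that
\[
\sup_\sigma\|\ddot{\bar c}(\sigma)\|_0\le\delta^{3/2},\qquad |\bar c|_k\le C_k\delta^{-5}|c|_k\quad\text{for all }k\ge1.
\]
In particular $|\bar c|_0\le|c(1)|_0+\delta^{3/2}$, and $\dot{\bar c}(0)$ is within $\delta^{3/2}$ of $c(1)-e$.
\end{lemma}

\begin{proof}
The formula
\[
Tc(\sigma)=c\big(\tfrac{1+\sigma}2\big)\,c\big(\tfrac12\big)^{-1}\,c\big(\tfrac\sigma2\big)
\]
defines a path with the same endpoint as $c$. Put $c_n=T^nc$ and $A_n=\sup\|\ddot c_n\|_0$. By \eqref{eq:two} and the chain rule, as long as $|c_n|_2$ is small,
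\[
|c_{n+1}|_k\le(3+C_k|c_n|_1)|c_n|_k,\qquad A_{n+1}\le\tfrac12A_n+C|c_n|_2^2,\qquad |c_n|_0\le\delta+A_n.
\]
Let $\beta_n=(2/3)^n\eta$. We claim that $A_n\le\beta_n$ and $|c_n|_{100}\le4^n\eta$, up to and including the first $n$ with $\beta_n<\delta^{3/2}$. Suppose this holds for $n$, and $\beta_n\ge\delta^{3/2}$. Then $|c_n|_0\le2\beta_n^{2/3}$ and $|c_n|_{100}\le\beta_n^{-4}$, so $|c_n|_2\le C\beta_n^{0.57}$ by interpolation. For small $\eta$ the claim follows for $n+1$.

Take $\bar c=c_n$ for the first $n$ with $\beta_n<\delta^{3/2}$. Then $3^n\le C\delta^{-5}$, and the product $\prod_i(1+C_k\beta_i^{0.57})$ converges.
\end{proof}

The second lemma is a quantitative Trotter formula. Fix an integer $s\ge200$, a number $0<\tau<1$ and a sequence $(H(k))_{k\ge1}$. An \emph{atom} is a vector field $\lambda\dot c(0)$, where $c$ is a path and
\[
|\lambda|\le\tau^{-1},\qquad |\lambda|\,|c|_{s+2}\le1,\qquad |c|_k\le H(k)\quad\text{for all }k.
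\]
Let $\mathcal K$ be the $C^0$-closed convex hull of the atoms.

\begin{lemma}\label{lem:trotter}
Let $u_t\in\beta(t)\mathcal K$ be piecewise continuous, with $\beta=\int\beta(t)\,dt$ smaller than a constant depending on $M$ and $s$. There is a path $c'$ whose endpoint is within $C\tau$ of the flow of $u$, such that
\[
|c'|_{s+1}\le C\beta,\qquad |c'|_k\le C_k\tau^{-d-2}H(k)\quad\text{for all }k.
\]
\end{lemma}

\begin{proof}
Cut the time interval into $n=\lceil\tau^{-2}\rceil$ pieces of equal $\beta$-mass. The integral of $u$ over a piece lies in $\frac\beta n\mathcal K$. Elements of $\mathcal K$ are $1$-Lipschitz. Apply Carath\'eodory's theorem to their values on a $\tau$-dense set of at most $C\tau^{-d}$ points. It shows that the integral is within $C\tau/n$ of a sum $\sum\mu_i\lambda_i\dot c_i(0)$ with at most $C\tau^{-d}$ terms, where the $\lambda_i\dot c_i(0)$ are atoms, $\mu_i\ge0$ and $\sum\mu_i=\beta/n$.

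Let $c'$ be the product, in chronological order, of all the paths $\sigma\mapsto c_i(\sigma\mu_i|\lambda_i|)^{\operatorname{sign}\lambda_i}$. Such a factor has $|\cdot|_{s+1}\le C\mu_i$ and $|\cdot|_k\le C_kH(k)$, so \eqref{eq:short} gives both bounds on $c'$. Since $\mu_i|\lambda_i|\le\tau$, the endpoint of the factor is within $C\mu_i\tau$ of $e+\mu_i\lambda_i\dot c_i(0)$. So the error on each piece is at most $C\tau/n$, and the total error is at most $C\tau$.
\end{proof}

\subsection{Words}
In a free nilpotent Lie algebra, the logarithm of an iterated group commutator of exponentials of the generators is the corresponding iterated bracket plus terms of higher degree. These logarithms therefore span the derived algebra. Hence for each $N\ge1$ there are finitely many words $w_l$, $l\ge1$, in the commutator subgroup of the free group on two letters, and polynomials $\gamma_l$ with $\gamma_l(0)=0$, such that
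\begin{equation}\label{eq:bch}
\log(e^Be^{\epsilon A})=\epsilon A+B+\sum_l\gamma_l(\epsilon)\log w_l(e^A,e^B)
\end{equation}
modulo terms of degree greater than $N$ in $A,B$. Fix such a \emph{system of order $N$} for each $N$, empty for $N=1$. Its \emph{complexity} is the least integer $n\ge N$ that bounds the lengths of the words and satisfies $\sum|\gamma_l(\epsilon)|\le n\epsilon$ on $[0,1]$.

On $\Diff(M)$ we replace the logarithm by
\[
\log_Nr=\sum_{i=1}^N\frac{(-1)^{i-1}}{i}\binom Ni\ell(r^i).
\]
This is the derivative at $0$ of the polynomial interpolating $i\mapsto\ell(r^i)$ at $0,\dots,N$. So $\log_N(\exp B)-B$ has vanishing $N$-jet at $B=0$.

\begin{lemma}\label{lem:defect}
For a system of order at least $N$ and $0<\epsilon\le1$, the smooth map
\[
\Theta(A,r)=\epsilon A+\log_Nr+\sum_l\gamma_l(\epsilon)\log_Nw_l(\exp A,r)-\log_N(r\exp\epsilon A)
\]
has vanishing $N$-jet at $(0,e)\in\X(M)\times\Diff(M)$.
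\end{lemma}

\begin{proof}
The Baker--Campbell--Hausdorff formula holds in $\Diff(M)$ as an identity of Taylor series, so the $N$-jet of $\Theta(A,\exp B)$ vanishes by \eqref{eq:bch}. The derivative of $\exp$ at $0$ is the identity, so substituting $r=\exp B$ does not change the lowest non-zero Taylor term.
\end{proof}

\section{A substitute for the logarithm}\label{sec:log}

\subsection{Scales}
We choose constants in the following order. First come a large integer $s\ge200$ and an integer $q$ depending only on $d$, both determined in the proof of Lemma \ref{lem:key}. Then we put
\[
p=11(q+1),\qquad K=4s(s+2)p.
\]
Finally we choose $\rho_0>0$ very small. Inequalities that hold for small $\rho_0$ are used without comment. Up to and including Lemma \ref{lem:key}, the constants $C,C_k$ do not depend on $\rho_0$.

Put $\rho_{j+1}=\rho_j^{11/10}$ and $n_j=\lfloor\log\log(1/\rho_j)\rfloor$. For all $C$ and $\theta>0$ there is a $C'$ with
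\begin{equation}\label{eq:slow}
C^{(j+1)n_j}\le C'\rho_j^{-\theta}.
\end{equation}
At \emph{depth} $j$ we use the system of words of highest order among those of complexity at most $n_j$. Its order tends to infinity with $j$.

For $t\in(0,1]$ let $\hat t$ be the power of two in $[t,2t)$, and let $j(t)$ be the least $j$ with $\rho_j^{10}\le t$. For $j\ge j(t)$ put
\[
\delta_j=\begin{cases}\rho_0\hat t&\text{if }j=j(t),\\ \rho_j\hat t&\text{if }j>j(t),\end{cases}
\qquad \zeta_j=\delta_j^{1-1/s},\qquad \epsilon_j=\delta_j^{1/2},\qquad h_j=\hat t\rho_j^{6/5}.
\]
If $j=j(t)\ge1$ then $\hat t\le\rho_j^9$. Hence in all cases
\[
\rho_j^{11}\le\delta_j\le\rho_j,\qquad \delta_j^{3/2}\le\hat t\rho_j^{3/2},\qquad \delta_{j+1}\le\rho_0^{1/10}\delta_j.
\]
The choices made below depend on $t$ only through $\hat t$ and $j(t)$. So at each depth there are only finitely many cases.

\subsection{Selecting elements of $\g$}
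Fix $t$ and $j\ge j(t)$. Choose an $h_j$-dense set of at most $Ch_j^{-d}$ points of $M$. Let $\ev(v)\in\RR^I$ be the list of the coordinates of the values of $v$ at these points, and give $\RR^I$ the maximum norm. We call the elements $\alpha\in\mathbb Z^I$ \emph{cells}. A path $c$ is \emph{admissible} for $\alpha$ if
\[
|c|_0\le2\delta_j,\qquad |c|_K\le\rho_j^{-p},\qquad |\ev\dot c(0)-h_j\alpha|\le3h_j.
\]
Only finitely many cells have an admissible path. By interpolation and the choice of $K$, admissible paths satisfy $|c|_{s+2}\le\zeta_j$.

We select a path $c_\alpha$ for every cell. If $\alpha=0$, or if $\alpha$ has no admissible path, it is the constant path. Otherwise, let $k\le K+j$ be the largest integer such that some admissible path has $|c|_k\le\rho_j^{-p}$. Among the admissible paths with this property, choose one whose norm $|c_\alpha|_{k+1}$ is within $1$ of the infimum. The following is immediate.

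\begin{lemma}[Priority]\label{lem:priority}
Let $K\le k\le K+j$. If $c$ is admissible for $\alpha$ and $|c|_k\le\rho_j^{-p}$, then $|c_\alpha|_{k+1}\le\max(\rho_j^{-p},|c|_{k+1}+1)$.
\end{lemma}

Let $\chi\ge0$ be smooth, supported in $(-1,1)$, with $\sum_{m\in\mathbb Z}\chi(\cdot-m)=1$. The functions $\psi_\alpha(\xi)=\prod_i\chi(\xi_i/h_j-\alpha_i)$ form a partition of unity on $\RR^I$, and
\begin{equation}\label{eq:partition}
\sum_\alpha|D^m\psi_\alpha(\xi)(v_1,\dots,v_m)|\le C_mh_j^{-(d+1)m}|v_1|\cdots|v_m|.
\end{equation}
Define
\[
R_j(r)=\sum_\alpha\psi_\alpha(\ev\kappa(r))\,\dot c_\alpha(0).
\]
This is a smooth map with values in a finite-dimensional subspace of $\g$. It satisfies $R_j(e)=0$ and $\|R_j(r)\|_{s+1}\le\zeta_j$.

A cell is \emph{near} $r$ if $|\ev\kappa(r)-h_j\alpha|\le2h_j$. Only cells near $r$ contribute to $R_j(r')$ when $r'$ is within $h_j$ of $r$. We say that $r$ is \emph{resolved} at depth $j$ if $|r|_0\le\delta_j$ and every cell near $r$ has an admissible path.

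\subsection{The tree}
Fix $t$. We use a tree whose root has depth $j(t)$. A node $\nu$ of depth $|\nu|=j$ has a child $\nu0$, and a child $\nu l$ for each word $w_l$ used at depth $j$. The root has weight $1$, and the other weights are $\gamma_{\nu0}=\gamma_\nu$ and $\gamma_{\nu l}=\gamma_\nu\gamma_l(\epsilon_j)$. The root and its descendants $0,00,\dots$ form the \emph{main branch}. All other nodes are \emph{lateral}.

Given a diffeomorphism $g$, and diffeomorphisms $z_\nu,a_\nu$ for all nodes, put
\begin{equation}\label{eq:tree}
r_{\mathrm{root}}=g,\qquad r_{\nu0}=r_\nu z_\nu^{-1},\qquad r_{\nu l}=w_l(a_\nu,r_{\nu0})\quad(l\ge1).
\end{equation}

\begin{lemma}\label{lem:tree}
Suppose that $|g|_s\le\rho_0^{1/3}$ and $|z_\mu|_s,|a_\mu|_s\le\rho_{|\mu|}^{1/3}$ for all $\mu$. Let $\nu$ have depth $j$.
\begin{itemize}
\item[(i)] We have $|r_\nu|_{100}\le\rho_0^{1/8}$. The norm $|r_\nu|_k$ is at most $C_k^{(j+1)n_j}$ times the largest of $|g|_k,|z_\mu|_k,|a_\mu|_k$ for $|\mu|<j$. As a function of these data, $r_\nu$ is $C^0$-Lipschitz with constant $C^{(j+1)n_j}$. The same holds for families.
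\item[(ii)] Let $\bar r_\nu$ be computed from another such $\bar g$, with the same $z_\mu,a_\mu$. Then $r_\nu\bar r_\nu^{-1}$ is a product of $m_\nu$ conjugates $b(g\bar g^{-1})^{\pm1}b^{-1}$. Here $b=b_{j-1}\cdots b_{j(t)}$, where $b_i$ is a word of length at most $n_i$ in $a_\mu$ and $\bar r_{\mu0}$, for the ancestor $\mu$ of depth $i$. On the main branch $m_\nu=1$ and $b=e$. Moreover $m_\nu\le n_j^j$ and
\begin{equation}\label{eq:weights}
\sum_{\nu\text{ lateral},\ |\nu|=j}|\gamma_\nu|m_\nu\le(\rho_0t)^{0.45}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use induction on the depth. While the $C^1$-norms are small, the last two bounds follow from \eqref{eq:long}. If $\mu$ has depth $i$ and $l\ge1$, then $w_l(e,\cdot)=e$ gives $|r_{\mu l}|_0\le C^{n_i}\rho_i^{1/3}$. Interpolating with the $C^s$-bound and using \eqref{eq:slow}, we get $|r_{\mu l}|_{100}\le\rho_i^{1/7}$. Every $r_\nu$ is such an element, or $g$, times some of the $z_\mu^{-1}$. Now apply \eqref{eq:short}.

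(ii) We have $r_{\mu0}\bar r_{\mu0}^{-1}=r_\mu\bar r_\mu^{-1}$. Also $w(a,f\bar r)w(a,\bar r)^{-1}$ is a product of conjugates of $f^{\pm1}$ by initial segments of $w(a,\bar r)$, one for each occurrence of the second letter. The sum in \eqref{eq:weights} is thus at most $\prod_i(1+n_i^2\epsilon_i)-1$.
\end{proof}

\subsection{The differential equation}
Let $\mathcal B$ be the set of vector fields with Lipschitz derivatives of order $s-1$ and $\|x\|_s\le\rho_0/2$. It is convex, and compact in $C^0$. For $x\in\mathcal B$ let $g=\kappa^{-1}(tx)$, so that $|g|_0\le\rho_0t$ and $|g|_s\le C\rho_0t$. We run the recursion \eqref{eq:tree} with
\[
Z_\nu=R_j(r_\nu),\qquad z_\nu=\exp Z_\nu,\qquad a_\nu=\exp(Z_\nu/\epsilon_j)\qquad(j=|\nu|).
\]
Then $|a_\nu|_{s+1}\le\delta_j^{0.49}$, so Lemma \ref{lem:tree} applies. Define
\[
L_t^J(g)=\sum_{|\nu|<J}\gamma_\nu Z_\nu+\sum_{|\nu|=J}\gamma_\nu\ell(r_\nu),\qquad J\ge j(t).
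\]

\begin{lemma}\label{lem:L}
The maps $L_t^J$ converge uniformly in $C^0$ to a $C^0$-continuous map $L_t$, and:
\begin{itemize}
\item[(i)] If $|r_\nu|_0\le\delta_j$ for all nodes of depth $j$, then $\|L_t(g)-L_t^j(g)\|_0\le\delta_j^{3/2-2/s}$.
\item[(ii)] The map $W_t(g)=L_t(g)\circ g-(g-e)$ satisfies $\|W_t(g)\|_s\le(\rho_0t)^{1.4}$.
\item[(iii)] If $r_\nu$ is resolved at depth $j=|\nu|$, then $|r_\mu|_0\le\delta_{j+1}$ for all children $\mu$ of $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For a node of depth $i$ we have $\ell(r_{\nu0})-\ell(r_\nu)=-P\big((z_\nu-e)\circ r_\nu^{-1}\big)$, which is within $C\zeta_i(|r_\nu|_0+\zeta_i)$ of $-Z_\nu$. Also $|r_{\nu l}|_0\le C^{n_i}|r_{\nu0}|_0$, because $w_l(\cdot,e)=e$. With $\Sigma_i=\sum_{|\nu|=i}|\gamma_\nu||r_\nu|_0$ we obtain
\[
\|L_t^{i+1}-L_t^i\|_0\le C^{n_i}\epsilon_i(\Sigma_i+\zeta_i),\qquad \Sigma_{i+1}\le(1+\delta_i^{0.45})(\Sigma_i+C\zeta_i).
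\]
So $\Sigma_i\le C\zeta_j$ for all $i\ge j$, and summation gives (i). The case $j=j(t)$ gives the uniform convergence.

(ii) It suffices to bound $L^J_t(g)\circ g-(g-e)$ uniformly in $J$. Put $\zeta=\zeta_{j(t)}$. The element of depth $J$ on the main branch is $gf^{-1}$, where $f$ is the product of the preceding $z_\nu$. The main branch and the term $g-e$ therefore contribute
\begin{equation}\label{eq:main}
\sum_{\nu\text{ main},\ |\nu|<J} Z_\nu\circ g+(P\circ g)(g-f)-(g-e).
\end{equation}
The first order terms cancel, and $\sum\|Z_\nu\|_{s+1}\le C\zeta$. So \eqref{eq:main} has $C^s$-norm at most $C\zeta^2$.

For $\nu$ of depth $i$, \eqref{eq:two} gives $|r_{\nu0}|_s\le(1+C\zeta_i)|r_\nu|_s+C\zeta_i$. In particular $|r_\nu|_s\le C\zeta$ on the main branch. Since $r_{\nu l}$ is a product of conjugates of $r_{\nu0}^{\pm1}$ by powers of $a_\nu$, \eqref{eq:long} and \eqref{eq:conj} give $|r_{\nu l}|_s\le C^{n_i}|r_{\nu0}|_s$. Let $\Sigma'_i$ be the sum of $|\gamma_\nu||r_\nu|_s$ over the lateral nodes of depth $i$. Then
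\[
\Sigma'_{i+1}\le(1+\delta_i^{0.45})\Sigma'_i+C(\rho_0t)^{0.45}\zeta_i+C\delta_i^{0.45}\zeta.
\]
With \eqref{eq:weights}, the lateral nodes contribute at most $C(\rho_0t)^{0.45}\zeta$ in all. This proves (ii).

(iii) The fields $Z_\nu$ and $\kappa(r_\nu)$ are $1$-Lipschitz, and they agree up to $4h_j$ on an $h_j$-dense set. Hence $|r_{\nu0}|_0\le Ch_j$ and $|r_{\nu l}|_0\le C^{n_j}h_j\le\delta_{j+1}$.
\end{proof}

In the variable $x_t=\kappa(g_t)/t$, the equation
\begin{equation}\label{eq:ode}
\dot g_t=u_t\circ g_t,\qquad u_t=t^{-1}L_t(g_t)
\end{equation}
reads $\dot x_t=F_t(x_t)$, with $F_t(x)=t^{-2}PW_t(\kappa^{-1}(tx))$. By Lemma \ref{lem:L},
\begin{equation}\label{eq:F}
\|F_t(x)\|_s\le\rho_0^{4/3}t^{-2/3}.
\end{equation}
A \emph{trajectory} is a continuous solution $x:[0,1]\to\mathcal B$ of the corresponding integral equation. We prescribe its value at one end.

\begin{definition}
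An \emph{initial datum} is a field $X\in\g$ with $\|X\|_K<\rho_0^2$. It prescribes $x_0=X$, and its path is $\sigma\mapsto\exp\sigma X$. A \emph{final datum} is a path $c$ with $|c|_K<\rho_0^2$. It prescribes $g_1=c(1)$. A family of data is \emph{bounded} if the paths are bounded in every $C^k$.
\end{definition}

By \eqref{eq:F} and Schauder's fixed point theorem, there is a trajectory through every datum. So far it has finite regularity only, and we do not know that it is related to $\g$.

\section{Regularity of trajectories}\label{sec:reg}

Fix a bounded family of data, and consider all trajectories through them.

\begin{proposition}\label{prop:reg}
At every time $t$, and for every node $\nu$ of depth $j$, the element $r_\nu$ is resolved. The cells $\alpha$ near it satisfy $|c_\alpha|_k\le C_k\rho_j^{-p}$ for every $k$, with $C_k$ depending on the family only.
\end{proposition}

Let $H_j(k)$ be the supremum of $1$, of the norms $|\cdot|_k$ of the paths of the data, and of the $|c_\alpha|_k$ for all cells near some $r_\nu$ of depth less than $j$, at any time and on any of the trajectories. It is finite, and admissibility gives $H_j(K)\le\rho_j^{-10p/11}$. The next lemma produces a competitor for the selection at depth $j$ out of the earlier selections.

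\begin{lemma}\label{lem:key}
Suppose that all $r_\mu$ of depth less than $j$ are resolved, at all times. Let $j(t)\le j$ and $|\nu|=j$. Then $|r_\nu|_0\le\delta_j$, and there is a path $c$ with
\[
|c|_0\le2\delta_j,\qquad \|\dot c(0)-\kappa(r_\nu)\|_0\le h_j,\qquad |c|_k\le C_k\rho_j^{-q}H_j(k)\quad\text{for all }k.
\]
\end{lemma}

\begin{proof}
The bound on $r_\nu$ is Lemma \ref{lem:L}(iii), or holds by definition if $\nu$ is the root.

Write $\rho=\rho_j$. Call a path or a diffeomorphism \emph{cheap} if $|\cdot|_k\le C_k\rho^{-q'}H_j(k)$ for all $k$. The exponent $q'$ will be raised a fixed number of times, by amounts depending only on $d$, and $q$ is its last value. By the choice of $p$, cheap paths satisfy $|c|_K\le\rho^{-p}$.

Write $A\preceq B$ for $A\le C\rho^{-\vartheta/s}B$, where $\vartheta$ is a numerical constant independent of $s$. We take $s$ so large that each of the finitely many $\vartheta$ below is at most $s/100$. All times $t$ in the proof satisfy $t\ge\rho^{10}$. So by interpolation,
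\begin{equation}\label{eq:cheap}
|c|_0\preceq t\rho\quad\Longrightarrow\quad|c|_{s+2}\preceq t\rho\qquad\text{for cheap }c.
\end{equation}

If $j=0$ then $\nu$ is the root, and \eqref{eq:F} shows that $x_t$ is within $3\rho_0^{4/3}$ of the prescribed value. Take $c(\sigma)=\exp(\sigma tX)$ for an initial datum. For a final datum take $c(\sigma)=\bar c(\sigma t)$, where $\bar c$ is its straightening with $\delta=\rho_0^2$.

Now let $j\ge1$ and $t_*=\rho_{j-1}^{10}$. In Steps 1--4 all times lie in $[t_*,1]$, so that $j(t)<j$ and $\delta_j=\hat t\rho$.

\emph{Step 1: a reference curve.} At time $t_*$ the root has depth $j-1$. Let $\bar g_t$ be the flow of
\[
\bar u_t=t^{-1}\sum_{|\mu|<j}\gamma_\mu Z_\mu,
\]
starting at time $t_*$ from the element $z_{\mathrm{root}}$ of that time. Here the $Z_\mu$ are those of the trajectory at time $t$. We have $|\bar g_t|_{s+1}\le C\rho_0^{1-1/s}$. Put $f_t=\bar g_t^{-1}g_t$. Its velocity $\dot f_t\circ f_t^{-1}$ is $\Ad_{\bar g_t}^{-1}(u_t-\bar u_t)$. By Lemma \ref{lem:L}, $|f_{t_*}|_0\le Ct_*\rho$ and $\|u_t-\bar u_t\|_0\le C\rho$. So $|f_t|_0\le Ct\rho$.

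For $|\mu|\le j$ let $\bar r_\mu$ be computed from $\bar g_t$, with the $z$'s and $a$'s of the trajectory at time $t$. By Lemma \ref{lem:tree} and interpolation with the $C^s$-norms,
\begin{equation}\label{eq:small}
|f_t|_1,\quad t\|u_t-\bar u_t\|_1,\quad |\bar r_\nu|_1\ \preceq\ t\rho\qquad(|\nu|=j).
\end{equation}
In the same way $|\bar r_{\mu0}|_3\le\rho_i^{1/2}$ for $|\mu|=i<j$. So the words $b_i$ in Lemma \ref{lem:tree}(ii) satisfy $|b_i|_3\le\rho_i^{1/3}$, and $|b|_3\le C\rho_0^{1/3}$.

\emph{Step 2: cheap approximations.} Apply Lemma \ref{lem:trotter} with $\tau=\rho^{100}$ and $H=H_j$. The fields $\zeta_i^{-1}\dot c_\alpha(0)$ used at the depths $i<j$ are atoms. Hence $\bar g_t$, $z_\mu$ and $a_\mu$, for $|\mu|<j$, are within $C\rho^{100}$ of endpoints of cheap paths that satisfy the hypotheses of Lemma \ref{lem:tree}.

Run \eqref{eq:tree} on these paths. By Lemma \ref{lem:tree} and \eqref{eq:slow}, each $\bar r_\mu$ is within distance $\preceq\rho^{100}$ of the endpoint of a cheap path with $|\cdot|_{100}\le\eta$. By \eqref{eq:long} and interpolation, each of the elements
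\begin{equation}\label{eq:elements}
\bar g_t^{-1},\qquad \bar g_t^{-1}b\,\bar g_t
\end{equation}
is within $\rho^{30}$, in $C^2$, of a cheap element of $G_0$.

Call a vector field $v$ \emph{$t$-good} if there is a cheap path $c$ with
\[
|c|_0\preceq t\rho,\qquad \|\dot c(0)-v\|_0\preceq t\rho^{3/2}.
\]
By Lemma \ref{lem:straight} and \eqref{eq:small}, the fields $\ell(\bar r_\nu)$ with $|\nu|=j$ are $t$-good.

Put $t_1=1$ for a final datum and $t_1=t_*$ for an initial datum. Then $\kappa(f_{t_1})$ is $t_1$-good too. Indeed, in the first case $g_1$ is the endpoint of the path of the datum. In the second case $g_{t_*}$ is within $Ct_*^{4/3}\le Ct_*\rho^3$ of $\exp(t_*X)$, by \eqref{eq:F}. In both cases we multiply this path by the inverse of the cheap path for $\bar g_{t_1}$, and straighten the product.

\emph{Step 3: a linear equation.} We have $g_t\bar g_t^{-1}=\bar g_tf_t\bar g_t^{-1}$. By Lemma \ref{lem:tree}(ii), \eqref{eq:first} and \eqref{eq:small},
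\[
\ell(r_\nu)=\ell(\bar r_\nu)+\sum_b\pm\Ad_{b\bar g_t}\kappa(f_t)\qquad(|\nu|=j),
\]
up to an error $\preceq(t\rho)^2$. By Lemma \ref{lem:L}(i), up to an error $\preceq(t\rho)^{3/2}$,
\[
t\frac{d}{dt}\kappa(f_t)=\sum_{|\nu|=j}\gamma_\nu\Ad_{\bar g_t}^{-1}\ell(r_\nu).
\]
On the main branch, the term with $b=e$ contributes exactly $\kappa(f_t)$ to the right side. So $\xi_t=\kappa(f_t)/t$ satisfies
\begin{equation}\label{eq:linear}
\dot\xi_t=A_t\xi_t+t^{-2}\sum_{|\nu|=j}\gamma_\nu\Ad_{\bar g_t}^{-1}\ell(\bar r_\nu)+\mathcal E_t,\qquad \|\mathcal E_t\|_0\preceq t^{-1/2}\rho^{3/2}.
\end{equation}
Here $A_t$ is a linear combination of the operators $\Ad_{\bar g_t^{-1}b\bar g_t}$, which have norm at most $2$ on $C^0$. By \eqref{eq:weights}, the absolute values of its coefficients add up to at most $t^{-1}(\rho_0t)^{0.45}$. The integral of this function is less than $1/2$.

\emph{Step 4: the solution is cheap.} Solve \eqref{eq:linear} from time $t_1$ by variation of constants, and expand the propagator of $A_t$ in iterated integrals. Truncate the expansion at the least $n$ with $n!\ge\rho^{-2}$. Then $n=o(\log(1/\rho))$, so $C^n\preceq1$ and $C_k^n\le C_k'\rho^{-1}$.

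Since $\int_{t_*}^1dt/t\preceq1$, we find the following. Up to an error $\preceq\rho^{3/2}$, the field $\xi_t$ is the integral, against a signed measure of total variation $\preceq1$, of fields of the form
\[
(t')^{-1}\Ad_Bv.
\]
Here $v$ is $t'$-good, and $B$ is a product of at most $n+1$ elements \eqref{eq:elements}, taken at various times.

Let $c$ be a cheap path for $v$, and let $B'$ be the product of the cheap approximations of the factors of $B$. By \eqref{eq:long}, the path $B'c(B')^{-1}$ is cheap and has $|\cdot|_0\preceq t'\rho$. So its $C^{s+2}$-norm is $\preceq t'\rho$ by \eqref{eq:cheap}. Its initial velocity $\Ad_{B'}\dot c(0)$ is within distance $\preceq t'\rho^{3/2}$ of $\Ad_Bv$.

Consequently $\kappa(f_t)=t\xi_t$ is within distance $\preceq t\rho^{3/2}$ of $\beta\mathcal K$, for some $\beta\preceq t\rho$. Now $\mathcal K$ is formed from cheap paths, again with $\tau=\rho^{100}$. Apply Lemma \ref{lem:trotter} to a time-independent field in $\beta\mathcal K$. We get a cheap path with $|\cdot|_{s+1}\preceq t\rho$ whose endpoint is within distance $\preceq t\rho^{3/2}$ of $f_t$. Multiplying on the left by the path for $\bar g_t$, we obtain a cheap path $c^t$ with
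\[
|c^t|_s\le\rho_0^{1/3},\qquad \|c^t(1)-g_t\|_0\preceq t\rho^{3/2}.
\]

\emph{Step 5: conclusion.} Let $t\ge t_*$. Run \eqref{eq:tree} on $c^t$ and on the cheap paths for the $z_\mu,a_\mu$. This gives a cheap path with $|\cdot|_{100}\le\eta$ that ends within distance $\preceq t\rho^{3/2}$ of $r_\nu$. Its straightening with $\delta=2\delta_j$ is the required path, because $h_j=\hat t\rho^{6/5}$.

If $\rho^{10}\le t<t_*$, then $\nu$ is the root and $\kappa(r_\nu)=tx_t$. By \eqref{eq:F}, $x_t$ is within $t_*^{1/3}\le\rho^3$ of $x_{t_*}$. Let $\bar c$ be the straightening of $c^{t_*}$ with $\delta=t_*$. Then $c(\sigma)=\bar c(\sigma t/t_*)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
The path in Lemma \ref{lem:key} has $|c|_K\le\rho_j^{-p}$, so it is admissible for every cell near $r_\nu$. By induction on $j$, all $r_\nu$ are resolved.

We show by induction on $k\ge K$ that $\theta_j(k)=\rho_{j-1}^pH_j(k)$ is at most $1$ for all large $j$. This holds for $k=K$. Suppose it holds for $k$. Then for large $j$ the paths in Lemma \ref{lem:key} satisfy $|c|_k\le C_k\rho_j^{1-p}\le\rho_j^{-p}$. So Lemma \ref{lem:priority} gives
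\[
H_{j+1}(k+1)\le\max\big(\rho_j^{-p},\,C\rho_j^{-q}H_j(k+1)\big),
\]
that is, $\theta_{j+1}(k+1)\le\max(1,C\rho_j\theta_j(k+1))$. Since $\rho_j\to0$, the claim follows for $k+1$.
\end{proof}

From here on, constants may depend on $\rho_0$ and on the bounded family.

\begin{corollary}\label{cor:reg}
Along the trajectories, $Z_\nu$ and $r_\nu-e$ are $O(\delta_j^{0.9})$ at depth $j$. Moreover $u_t\in\g$ and $g_t\in N(\g)$, the fields $x_t$ form a bounded subset of $\X(M)$, and $x_0\in\g$.
\end{corollary}

\begin{proof}
For the cells near $r_\nu$ we have $|c_\alpha|_0\le2\delta_j$ and $|c_\alpha|_k\le C_k\delta_j^{-p}$ for all $k$. So $\dot c_\alpha(0)=O(\delta_j^{0.9})$ by interpolation. Since $|r_\nu|_0\le\delta_j$, it follows that $L_t(g_t)=\sum_\nu\gamma_\nu Z_\nu$. The series converges in $\g$, and its sum is $O(t^{0.9})$. Thus $g_t$ is the flow of an integrable curve in $\g$, and $g_t-e=O(t^{0.9})$. The bound on $r_\nu$ follows from Lemma \ref{lem:tree}(i) and interpolation.

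Next, $W_t(g_t)=O(1)$, so Lemma \ref{lem:L}(ii) and interpolation give $W_t(g_t)=O(t^{5/4})$. Hence $\dot x_t=O(t^{-3/4})$, and $x_t$ is bounded and continuous in $\X(M)$ up to $t=0$. The same estimate gives $u_t-x_t=O(t^{1/4})$. So $x_0=\lim_{t\to0}u_t\in\g$.
\end{proof}

\section{Smooth dependence on the data}

Keep a bounded family of data, and let $S_t\subset\X(M)$ be the set of values at time $t$ of its trajectories. We regard $Z_\nu$ and $r_\nu$ as smooth functions of $y=\kappa(g)$. Derivatives are evaluated on directions in a bounded subset of $\X(M)$, unless a norm of the direction is displayed. For a number $\omega$, let $T_j$ be the set of points in the convex hull of $tS_t$ that are within $\rho_j^\omega$ of $tS_t$.

\begin{lemma}\label{lem:moderate}
There is an $\omega\ge20$, depending only on $d$, such that the following hold on $T_j$.
\begin{itemize}
\item[(i)] For $|\nu|=j$, both $Z_\nu$ and $r_{\nu0}-e$ are $O(\delta_j^{0.9})$, and their derivatives of order $m$ are $O(\rho_j^{-\omega(m+1)})$.
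\item[(ii)] For $|\mu|\le j$ we have $DZ_\mu(y)v=O(\rho_j^{-\omega}\|v\|_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $\omega_1,\omega_2$ depend only on $d$. By \eqref{eq:partition} and \eqref{eq:long}, passing from a node of depth $i$ to its children multiplies the $C^0$-Lipschitz constant in $y$ by at most $\rho_i^{-\omega_1}$. Also $\prod_{i\le j}\rho_i\ge\rho_j^{11}$. So for large $\omega$, within distance $2\rho_j^\omega$ of a point of $tS_t$ the $r_\mu$ and $r_{\mu0}$ with $|\mu|\le j$ move by less than $\rho_j^{20}\le h_j$. Therefore only cells covered by Proposition \ref{prop:reg} contribute there. This gives (ii), and the first part of (i) follows as in Corollary \ref{cor:reg}.

For the derivatives, consider the family $y+\rho_j^\omega\sum\lambda_iv_i$, with $\lambda$ in the unit cube and $\sum\|v_i\|_s\le1$. For large $\omega$, all of $r_\mu$, $z_\mu$, $a_\mu$ and $h_{|\mu|}^{-d-1}\ev\kappa(r_\mu)$ are Lipschitz in $\lambda$ with constant at most $\rho_0$. Apply \eqref{eq:partition} and the tame estimates on the product of the cube with $M$. They show that depth $i$ multiplies $1+|r_\mu|_k$ by at most $C_k^{n_i}\rho_i^{-\omega_2}$. So these families are $O(\rho_j^{-\omega})$ if $\omega$ is large. Undoing the scaling proves (i).
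\end{proof}

\begin{proposition}\label{prop:derivatives}
For $x\in S_t$ and $m\ge1$ there are continuous $m$-linear maps $D^mF_t(x)$ on $\X(M)$ with the following properties, uniformly in $t$ and $x$.
\begin{itemize}
\item[(i)] $\|DF_t(x)v\|_k\le C_kt^{-2/3}\|v\|_k$ for every $k\ge0$.
\item[(ii)] $D^mF_t(x)=O(1)$ for $m\ge2$.
\item[(iii)] $\|F_t(x')-F_t(x)-DF_t(x)(x'-x)\|_0\le C\|x'-x\|_0^{3/2}$ for $x,x'\in S_t$.
\item[(iv)] Along a $C^m$-curve in $\X(M)$ with values in $S_t$, the map $F_t$ and its derivatives are $C^m$ and obey the chain rule.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $m\ge2$, and let $N$ be large. Define $\tilde L_t^J$ like $L_t^J$, with $\log_Nr_\nu$ in place of $\ell(r_\nu)$. Let $\tilde W^J_t$ and $\tilde F^J_t$ be the corresponding versions of $W_t$ and $F_t$. These are smooth maps, and $\tilde F_t^J\to F_t$ on $S_t$ by Corollary \ref{cor:reg}. We have $\tilde L_t^{j(t)}=\log_N$, and
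\[
\Delta^j:=\tilde L_t^{j+1}-\tilde L_t^j=\sum_{|\nu|=j}\gamma_\nu\,\Theta(Z_\nu/\epsilon_j,r_{\nu0}),
\]
with $\Theta$ as in Lemma \ref{lem:defect}, for the system of depth $j$.

By \eqref{eq:long}, each derivative of $\Theta$ is $O(C^{n_j})$ on bounded, $C^1$-small sets. On $T_j$ its arguments differ from $(0,e)$ by $O(\rho_j^{0.4})$. If the system has order at least $N$, then Taylor's formula and \eqref{eq:slow} show that $D^i\Theta=O(\rho_j^{(N-i)/3})$ at these arguments. For the finitely many other $j$, this holds with a larger constant. By Lemma \ref{lem:moderate}, if $N$ is large enough in terms of $m$, then
\begin{equation}\label{eq:negligible}
D^i\Delta^j=O(\rho_j^{10\omega})\quad\text{on }T_j,\qquad 0\le i\le m.
\end{equation}
So the derivatives of $\tilde F^J_t$ up to order $m$ converge uniformly on $S_t$. Their limits do not depend on $N$, by the same estimate applied to $\log_N-\log_{N'}$. We define $D^iF_t$ as these limits. This gives (iv). It also gives (ii), since $D^m\tilde F^J_t=t^{m-2}PD^m\tilde W^J_t$.

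(iii) Let $J\ge j(t)$ be least with $\rho_J^\omega<t\|x'-x\|_0$. The segment from $tx$ to $tx'$ lies in $T_j$ for all $j<J$, so $D^2\tilde F_t^J=O(1)$ on it. The Taylor remainder of $\tilde F^J_t$ is thus at most $C\|x'-x\|_k^2$ for some $k$. As $S_t$ is bounded, this is at most $C\|x'-x\|_0^{3/2}$ by interpolation. By \eqref{eq:negligible}, the terms with $j\ge J$ contribute at most $Ct^{-2}\rho_J^{10\omega}\le C\|x'-x\|_0^2$.

(i) We must show that $\lim_JD\tilde W^J_t$ has operator norm at most $C_kt^{1/3}$ on $C^k$. Treat the $Z_\mu$ as independent variables, and split the derivative accordingly.

The part coming from the variation of the $Z_\mu$ involves only the $\Delta^j$. By Lemma \ref{lem:moderate}(ii) and the bound on $D\Theta$, its value on $v$ is $O(\sum_j\rho_j^{10\omega}\|v\|_0)$. This is $O(t\|v\|_0)$, since $\rho_{j(t)}^{10}\le t$.

In the other part the $Z_\mu$ are frozen. Here we may replace $\log_N$ by $\ell$. Indeed, their difference has vanishing $1$-jet at $e$, while $r_\nu-e=O(\delta_J^{0.9})$ and the frozen derivative of $r_\nu$ is $O(\rho_J^{-0.1})$. So for each $v$ the change tends to $0$ as $J\to\infty$.

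The main branch now contributes the derivative of \eqref{eq:main}. On a variation $g'$ of $g$, which satisfies $(P\circ g)g'=g'$, this derivative is
\[
\sum(DZ_\nu\circ g)g'+\big((DP\circ g)g'\big)(g-f).
\]
It is a multiplication operator with coefficients $O(t^{0.9})$. The lateral terms $\gamma_\nu Z_\nu\circ g$ obey the same bound.

Finally, consider a lateral node of depth $J$. By Lemma \ref{lem:tree}(ii), the variation of $r_\nu$ is given by $r_\nu'\circ r_\nu^{-1}=\sum_b\pm\Ad_b(g'\circ g^{-1})$, with $m_\nu$ terms. The elements $b$ are bounded in every $C^k$, by \eqref{eq:short} and Corollary \ref{cor:reg}. So the derivative of $\ell(r_\nu)\circ g$ has norm at most $C_km_\nu$ on $C^k$. By \eqref{eq:weights}, these nodes contribute at most $C_kt^{0.45}$.
\end{proof}

\begin{theorem}\label{thm:smooth}
Any two trajectories of a bounded family of data satisfy
\begin{equation}\label{eq:gronwall}
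\|x_t-x'_t\|_0\le C\|x_{t'}-x'_{t'}\|_0\qquad\text{for all }t,t'\in[0,1].
\end{equation}
In particular, the trajectory through a datum is unique. If the datum depends smoothly on a real parameter $\lambda$, then so does $x_t$, and each $\lambda$-derivative is locally bounded, uniformly in $t$.
\end{theorem}

\begin{proof}
By (i) and (iii) of Proposition \ref{prop:derivatives}, $F_t$ is $C^0$-Lipschitz on $S_t$ with constant $Ct^{-2/3}$. This is integrable, so Gronwall's lemma gives \eqref{eq:gronwall}.

Let $\lambda$ range over a compact interval, and let $t_0\in\{0,1\}$ be the time at which the value is prescribed. By (i), the linear equation
\begin{equation}\label{eq:variation}
\dot\xi_t=DF_t(x_t(\lambda))\xi_t,\qquad \xi_{t_0}=\partial_\lambda x_{t_0}(\lambda)
\end{equation}
has a propagator that is bounded on every $C^k$. By (iii) and Gronwall's lemma,
\[
\|x_t(\lambda')-x_t(\lambda)-(\lambda'-\lambda)\xi_t(\lambda)\|_0\le C|\lambda'-\lambda|^{3/2}.
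\]
So $x_t$ is $C^1$ in $\lambda$ with values in $C^0$, and its derivative is $\xi_t$. Both $x_t$ and $\xi_t$ are bounded in $\X(M)$, so by interpolation $x_t$ is $C^1$ with values in $\X(M)$.

Suppose that $x_t$ is $C^m$ in $\lambda$, with derivatives bounded uniformly in $t$. By (ii) and (iv), the coefficient in \eqref{eq:variation} is then $C^m$ in $\lambda$, with uniformly bounded derivatives of orders $1,\dots,m$. By variation of constants, $\xi_t$ is $C^m$ with uniformly bounded derivatives. Hence $x_t$ is $C^{m+1}$.
\end{proof}

\section{Lie groups of diffeomorphisms}

\subsection{The Lie group of a stable subalgebra}
We recall two facts about Fr\'echet spaces \cite{KM}. A subset is open if its preimage under every smooth curve is open. A map between open subsets is smooth, and in particular continuous, if it takes smooth curves to smooth curves.

We also use the formula for the variation of the flow $g_t$ of a field $u_t$ that depends on a parameter, with $g_0=e$:
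\begin{equation}\label{eq:duhamel}
(\partial_\lambda g_1)\circ g_1^{-1}=\int_0^1\Ad_{g_1g_t^{-1}}\partial_\lambda u_t\,dt.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\g\subset\X(M)$ be a stable closed subalgebra, and let $G$ be a group with $G_0\subset G\subset N(\g)$. Then $G$ is a regular Lie group, modelled on $\g$, whose smooth curves are exactly the $\g$-curves in $G$. Its identity component is $G_0$, and the inclusion into $\Diff(M)$ identifies its Lie algebra with $\g$.
\end{theorem}

\begin{proof}
Give $G$ the final topology for the $\g$-curves in $G$. Translations are homeomorphisms, and the inclusion into $\Diff(M)$ is continuous, so $G$ is Hausdorff. Let $\mathcal U\subset\g$ be the set of initial data, and $\mathcal V\subset G_0$ the set of endpoints of final data. Define
\[
\Phi:\mathcal U\to N(\g),\quad X\mapsto g_1,\qquad\qquad \Psi:\mathcal V\to\g,\quad g_1\mapsto x_0,
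\]
using the trajectory through the datum. These maps are well defined by Corollary \ref{cor:reg} and \eqref{eq:gronwall}. The constant $x_t=0$ is a trajectory, so $\Phi(0)=e$.

Let $\varphi$ be a $\g$-curve with $\varphi(0)=c(1)$, for a final datum $c$. Then
\[
\sigma\mapsto\varphi(\sigma\lambda)\varphi(0)^{-1}c(\sigma)
\]
is, for small $\lambda$, a smooth family of final data with endpoints $\varphi(\lambda)$. So $\mathcal V$ is open in $G$, and by Theorem \ref{thm:smooth} the map $\Psi$ takes $\g$-curves to smooth curves.

Conversely, take a smooth curve in $\mathcal U$. By Theorem \ref{thm:smooth} the elements $g_t$ depend smoothly on the parameter. So do the fields $u_t\in\g$, with bounded derivative, since $P(u_t\circ g_t)=x_t+tF_t(x_t)$. By \eqref{eq:duhamel}, $\Phi$ takes smooth curves to $\g$-curves.

In particular $\sigma\mapsto\Phi(\sigma X)$ is a path, and it depends continuously on $X$ in every $C^k$. So $\Phi(U)\subset\mathcal V$ for some open neighbourhood $U\subset\mathcal U$ of $0$. By uniqueness of trajectories, $\Psi\circ\Phi$ is the identity on $U$, and $\Phi(\Psi(g))=g$ whenever $\Psi(g)\in U$. Thus $\Phi(U)=\Psi^{-1}(U)$ is open, and $\Phi:U\to\Phi(U)$ is a homeomorphism under which smooth curves correspond to $\g$-curves.

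The maps $X\mapsto\Phi(X)g$, for $g\in G$, therefore form a smooth atlas, and the smooth curves of this manifold are the $\g$-curves. Products and inverses of $\g$-curves are $\g$-curves, so $G$ is a Lie group with identity component $G_0$.

The differential of the inclusion at $e$ is injective by \eqref{eq:gronwall}. Its image consists of the velocities of $\g$-curves at $e$, so it is $\g$. By the open mapping theorem it is an isomorphism onto $\g$. Finally, the flow of a smooth curve in $\g$ is a $\g$-curve, and by \eqref{eq:duhamel} it varies along $\g$-curves when the curve depends on a parameter. So $G$ is regular.
\end{proof}

For finite-dimensional groups, the initiality in the next theorem is due to Iglesias-Zemmour and Karshon \cite{IK}.

\begin{theorem}\label{thm:algebra}
A closed subalgebra $\g\subset\X(M)$ is the Lie algebra of a regular initial Lie subgroup of $\Diff(M)$ if and only if it is stable. In that case $G_0$ is such a subgroup.
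\end{theorem}

\begin{proof}
A regular Lie subgroup contains $\exp\g$, and its adjoint action preserves $\g$. So stability is necessary. For the converse, we must show that a smooth curve $\varphi$ in $\Diff(M)$ with values in $G_0$ is a $\g$-curve. Since $\g$ is closed, it suffices to find in every interval a point where $\dot\varphi\circ\varphi^{-1}\in\g$.

The connected group $G_0$ is modelled on a separable Fr\'echet space, so countably many translates of $\Phi(U)$ cover it. The map $\Phi:U\to\Diff(M)$ is a continuous injection of Polish spaces. By the Lusin--Souslin theorem \cite[15.1, 15.2]{Kec}, its image is Borel and its inverse is Borel. After translating $\varphi$, we may thus assume that $\varphi(\lambda)\in\Phi(U)$ for a set of $\lambda$ of positive measure in the given interval. By Lusin's theorem, this set contains an infinite compact set $Q$ on which $X_\lambda=\Psi(\varphi(\lambda))$ is continuous.

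The $X_\lambda$ with $\lambda\in Q$ form a bounded family of data, so $\lambda\mapsto X_\lambda$ is $C^0$-Lipschitz on $Q$ by \eqref{eq:gronwall}. Let $\lambda_0$ be an accumulation point of $Q$. By Taylor's formula and interpolation,
\[
\varphi(\lambda)-\varphi(\lambda_0)=D\Phi(X_{\lambda_0})(X_\lambda-X_{\lambda_0})+O(|\lambda-\lambda_0|^{3/2})
\]
as $\lambda\to\lambda_0$ in $Q$. The first term on the right lies in the closed subspace $\g\circ\varphi(\lambda_0)$. Hence so does $\dot\varphi(\lambda_0)$.
\end{proof}

\subsection{Closed subgroups}
For a closed subgroup, stability is automatic.

\begin{theorem}\label{thm:closed}
Every closed subgroup $G\subset\Diff(M)$ is a regular initial Lie subgroup, with Lie algebra $\g=\{X\in\X(M):\exp(\RR X)\subset G\}$.
\end{theorem}

\begin{proof}
The set $\g$ is closed. Let $\varphi$ be a smooth curve in $\Diff(M)$ with values in $G$ and $\varphi(0)=e$. For small $t$ the elements $\varphi(t/n)^n$ are bounded in every $C^k$ by \eqref{eq:short}, and they converge in $C^0$ to $\exp(t\dot\varphi(0))$. So they converge in $\Diff(M)$, and $\dot\varphi(0)\in\g$.

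Thus $\g$ is the set of velocities of such curves. It is a closed linear subspace, invariant under $\Ad_G$, and hence a stable subalgebra. The flow of a curve in $\g$ is a limit of products of exponentials, so $G_0\subset G\subset N(\g)$. By the first paragraph, every curve in $G$ that is smooth in $\Diff(M)$ is a $\g$-curve. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Poisson diffeomorphisms}
We return to the question of the introduction.

\begin{theorem}\label{thm:poisson}
Let $(M,\pi)$ be a compact Poisson manifold. Then $\Diff(M,\pi)$ and $\Fol(M,\pi)$ are regular initial Lie subgroups of $\Diff(M)$, with Lie algebras $\X(M,\pi)$ and $\fol(M,\pi)$.
\end{theorem}

\begin{proof}
The group $\Diff(M,\pi)$ is closed, and the flow of $X$ preserves $\pi$ exactly when $\mathcal L_X\pi=0$. So Theorem \ref{thm:closed} gives the first statement.

The group $\Fol(M,\pi)$ need not be closed. However, $\g=\fol(M,\pi)$ is cut out of $\X(M,\pi)$ by the closed conditions $X_x\in\operatorname{im}\pi_x^\sharp$, and it is invariant under $\Diff(M,\pi)$. So it is a stable closed subalgebra, and $\Fol(M,\pi)\subset N(\g)$. The flow of a curve in $\g$ preserves $\pi$ and each leaf, so $G_0\subset\Fol(M,\pi)$. Symplectic leaves are initial submanifolds, so every smooth curve in $\Fol(M,\pi)$ is a $\g$-curve. Theorem \ref{thm:main} applies.
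\end{proof}

\begin{corollary}\label{cor:algebroid}
Let $\mathcal A$ be an almost injective Lie algebroid over a compact manifold $M$, and suppose that its anchor is a topological embedding $\Gamma(\mathcal A)\to\X(M)$. Then every smooth isotopy of $M$ through inner automorphisms of $\mathcal A$ is generated by a smooth curve in $\Gamma(\mathcal A)$.
\end{corollary}

\begin{proof}
The image $\g$ of the anchor is closed. It is stable, because the flow of a section acts by automorphisms of $\mathcal A$. The inner automorphisms are the time-one flows of time-dependent sections, so their base maps form the group $G_0$. Apply Theorem \ref{thm:algebra}.
\end{proof}

\small
\begin{thebibliography}{99}
\bibitem{BLM} H. Bursztyn, H. Lima and E. Meinrenken. Splitting theorems for Poisson and related structures. \emph{J. Reine Angew. Math.} 754 (2019), 281--312.
\bibitem{EM} D. G. Ebin and J. Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.} 92 (1970), 102--163.
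\bibitem{Glo1} H. Gl\"ockner. Fundamental problems in the theory of infinite-dimensional Lie groups. \emph{J. Geom. Symmetry Phys.} 5 (2006), 24--35. arXiv:math/0602078.
\bibitem{Glo2} H. Gl\"ockner. Solutions to open problems in Neeb's recent survey on infinite-dimensional Lie groups. arXiv:0801.1919.
\bibitem{GN} H. Gl\"ockner and K.-H. Neeb. \emph{Infinite-Dimensional Lie Groups}. arXiv:2602.12362.
\bibitem{Ham} R. S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.
\bibitem{Hor} L. H\"ormander. The boundary problems of physical geodesy. \emph{Arch. Rational Mech. Anal.} 62 (1976), 1--52.
\bibitem{IK} P. Iglesias-Zemmour and Y. Karshon. Smooth Lie group actions are parametrized diffeological subgroups. \emph{Proc. Amer. Math. Soc.} 140 (2012), 731--739.
\bibitem{Kec} A. S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.
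\bibitem{KM} A. Kriegl and P. W. Michor. \emph{The Convenient Setting of Global Analysis}. Amer. Math. Soc., 1997.
\bibitem{Les} J. Leslie. On the Lie subgroups of infinite dimensional Lie groups. \emph{Bull. Amer. Math. Soc.} 16 (1987), 105--108.
\bibitem{Mar} I. \Marcut. Poisson structures whose Poisson diffeomorphism group is not locally path-connected. arXiv:2001.00644.
\bibitem{MNR} L. Meersseman, M. Nicolau and J. Rib\'on. On the automorphism group of foliations with geometric transverse structure. arXiv:1810.07244.
\bibitem{Mil} J. Milnor. Remarks on infinite-dimensional Lie groups. In \emph{Relativity, Groups and Topology II}, North-Holland, 1984, 1007--1057.
\bibitem{Nee} K.-H. Neeb. Towards a Lie theory of locally convex groups. \emph{Japan. J. Math.} 1 (2006), 291--468.
\bibitem{Omo} H. Omori. \emph{Infinite Dimensional Lie Transformation Groups}. Lecture Notes in Math. 427, Springer, 1974.
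\bibitem{Ryb} T. Rybicki. On foliated, Poisson and Hamiltonian diffeomorphisms. \emph{Differential Geom. Appl.} 15 (2001), 33--46.
\bibitem{Smi} W. Smilde. Lie groups of Poisson diffeomorphisms. arXiv:2108.11490.
\end{thebibliography}

\end{document}
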